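# Mean Curvature Motion of Random Lozenge Tilings and the Lifshitz Law in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a hydrodynamic limit for the single-flip Glauber dynamics on lozenge tilings. The domain and the initial surface are arbitrary and may have frozen regions. In diffusive scaling the height function converges to the unique viscosity solution of an anisotropic mean curvature equation with Green–Kubo mobility, as predicted by Spohn. We deduce that droplets of the zero temperature Ising model on $\mathbb Z^3$ move by anisotropic mean curvature. In particular, the lifetime of a convex droplet of size $L$ is asymptotic to a constant times $L^2$, which is Lifshitz's law. The proof uses no spectral gap or mixing time estimate.

## 1. Introduction

A lozenge tiling is the projection of a stepped surface, the boundary of a stack of unit cubes. The equilibrium theory of these surfaces is well developed. A uniformly random tiling concentrates around the minimizer of a surface tension functional [CKP], which is described by the complex Burgers equation [KO]. Huang proved Gaussian Free Field fluctuations around it, first for polygons with one horizontal upper edge, using nonintersecting walks [H1], and recently for general simply connected polygons under nondegeneracy assumptions [H2].

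Much less is known about how the surface reaches equilibrium. The natural evolution adds or removes one cube at a time. Following Lifshitz [Lf], Spohn [Sp] predicted that it becomes a mean curvature flow driven by the same surface tension. We prove this prediction.

Let $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$, and regard $\mathbb Z^2$ as the triangular lattice with edges $(x,x+e_i)$. A *height function* has values $H(x)\in\mathbb Z-(x_1+x_2)/3$ and satisfies
$$\eta_i(x):=H(x+e_i)-H(x)+\tfrac13\in\{0,1\}.$$
The edges with $\eta_i=1$ are the short diagonals of the lozenges of type $i$. In the coordinates
$$x=-\textstyle\sum_iX_ie_i,\qquad H=(X_1+X_2+X_3)/3,\tag{1.1}$$
the graph of $H$ bounds a decreasing set of cubes in $\mathbb Z^3$. We interpolate $H$ linearly on triangles.

A *flip* changes one value $H(x)$ by $\pm1$, provided the result is a height function. Let $c_x$ be the indicator that $H(x)$ can be raised, let $H^x$ be the result, and put $D_xf=f(H^x)-f(H)$. Translations are denoted $\tau_x$.

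A slope $p$ has lozenge densities $\rho_i=p\cdot e_i+1/3$. Let $\mathcal T$ be the triangle where all $\rho_i\ge0$. For $p$ in its interior $\mathcal T^\circ$, let $\mathbb E_p$ denote expectation under the ergodic Gibbs measure $\nu_p$ of slope $p$. The surface tension and the mobility are
$$\sigma(p)=\frac1\pi\sum_i\int_0^{\pi\rho_i}\log(2\sin s)\,ds,\qquad \mu(p)=\inf_g\,\mathbb E_p\Big[c_0\Big(1+D_0\sum_y\tau_yg\Big)^2\Big],$$
where $g$ ranges over local functions of the tiling.

Let $D\subset\mathbb R^2$ be bounded and open. Let $R_n$ be unions of lattice triangles such that $R_n/n$ lies in $\overline D$ and eventually contains each compact subset of $D$. Fix $\lambda\in\mathbb R$. In the *Glauber dynamics* $H_n(x,t)$, each interior vertex of $R_n$ attempts to flip up at rate $e^{\lambda/2n}$ and down at rate $e^{-\lambda/2n}$. The main case is $\lambda=0$, where the uniform measure is reversible. Put $h_n(x,t)=H_n(nx,n^2t)/n$.

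**Theorem 1.1.** *The mobility $\mu$ is continuous and strictly positive on $\mathcal T^\circ$. Suppose that $h_n(\cdot,0)$ converges uniformly to a continuous function $h_0$ on $\overline D$. Then $h_n$ converges in probability, uniformly on bounded time intervals, to the unique viscosity solution (Definition 2.1) of*
$$\partial_th=\mu(\nabla h)\big(\operatorname{div}\nabla\sigma(\nabla h)+\lambda\big)\tag{1.2}$$
*with initial and boundary values $h_0$.*

**Corollary 1.2.** *Equation (1.2) has a unique stationary solution $h^*$ with these boundary values. For $\lambda=0$ it is the limit shape. For each $\varepsilon>0$ there is $T$ such that $\mathbb P(\sup_x|h_n(x,t_n)-h^*(x)|>\varepsilon)\to0$ for all $t_n\ge T$ and all initial tilings with the given boundary heights.*

Our second result concerns surfaces that are not graphs. In the *zero temperature Ising dynamics*, each site of $\mathbb Z^3$ has two clocks of rate one. When the first rings, the spin is set to minus if at least three neighbors are minus, and to plus otherwise. The second clock uses the threshold four. If the minus set is decreasing, this is the Glauber dynamics above with $\lambda=0$.

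Let $\hat e_i$ be the coordinate vectors of $\mathbb R^3$. For $q\in\mathbb R^3$ with nonzero coordinates, put $\rho_i=|q_i|/\|q\|_1$, let $\mu$ be the mobility at these densities, and define
$$\mathbf A(q)=\pi\mu\sum_i\cot(\pi\rho_i)\,T_i\otimes T_i,\qquad T_i=\hat e_i-\frac{q_i}{\|q\|_1}\operatorname{sgn}q .$$
The level set form of (1.2) with $\lambda=0$ is
$$\partial_tu=\operatorname{tr}\big(\mathbf A(\nabla u)D^2u\big).\tag{1.3}$$

**Theorem 1.3.** *(i) Let $u_0:\mathbb R^3\to\mathbb R$ be continuous and constant outside a compact set. Then (1.3) has a unique viscosity solution $u$ with initial value $u_0$ (Definition 7.1). Start the Ising dynamics from the minus set $\{X:u_0(X/n)>0\}$, and rescale space by $n$ and time by $n^2$. With probability tending to one, all spins are minus on any given compact subset of $\{u>0\}$ and plus on any given compact subset of $\{u<0\}$.*

*(ii) Let $K$ be a convex body with $0$ in its interior, and let $\tau_L$ be the time at which the minus droplet $\mathbb Z^3\cap LK$ disappears. Then $\tau_L/L^2$ converges in probability to a constant $t_K\in(0,\infty)$.*

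We obtain neither a closed formula for $\mu$ nor a rate of convergence. As usual in the level set theory, part (i) says nothing about the set $\{u=0\}$.

Several approaches to these questions are surveyed in [T2]. Funaki and Spohn [FS] derived mean curvature motion for Ginzburg–Landau interfaces, where the mobility is constant. For tilings, Luby, Randall and Sinclair [LRS] and Wilson [W] analyzed a dynamics that moves whole towers of cubes. Laslier and Toninelli [LT2] proved a hydrodynamic limit for a version of it, on the torus and for smooth non-frozen data. That dynamics satisfies a gradient condition, which fails for single flips.

For single flips the earlier results bound the time to equilibrium, up to logarithmic or $n^{o(1)}$ factors in the cases of [CMT, LT1, LT3]. The hexagon is studied in [AT]. For Ising droplets, motion by curvature was proved in two dimensions by Lacoin, Simenhaus and Toninelli [LST]. In three dimensions, $\tau_L$ was known to be of order $L^2$ up to logarithms [CMST].

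We now outline the proof. Varadhan's method for non-gradient systems [V] requires a sharp spectral gap and good mixing, whereas $\nu_p$ has power law correlations. We use monotonicity instead, in the spirit of [BaS, R]. It reduces Theorem 1.1 to the construction of trajectories that follow the linearized equation at amplitude $M\approx n^{0.02}$ on a torus of side $\ell\approx n^{0.51}$. Such trajectories have relative entropy $O(M^2)$, so local equilibrium follows from static estimates. There are four further ingredients.

- A Weitzenböck formula, analogous to that of Helffer and Sjöstrand [HS], turns the classification of closed forms into a Perron–Frobenius argument.
- The tower identity of [LRS, W] then determines the motion of plane waves in the three lattice directions.
- These waves account for all of the entropy production, so no other mode is excited. We prove this with an exponential form of the thermodynamic uncertainty relation of [BS].
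- Positive association upgrades weak convergence to uniform convergence.

The paper is organized as follows. Section 2 recalls the Gibbs measures and proves a comparison principle. Section 3 derives static estimates from nonintersecting walks. Section 4 classifies closed forms, and Section 5 treats the linear response. Section 6 proves Theorem 1.1 and Corollary 1.2, and Section 7 proves Theorem 1.3.

**Notations.** The constants $C,c>0$ may change from line to line. The vectors $k_1=(0,1)$, $k_2=(1,0)$, $k_3=(1,-1)$ satisfy $k_i\cdot e_i=0$, so $k_i\cdot x$ labels the lattice lines of direction $e_i$. We write $\mathcal F(p,X)=\mu(p)(\operatorname{tr}(D^2\sigma(p)X)+\lambda)$.

## 2. Gibbs Measures and Viscosity Solutions

We use the following facts [CKP, KOS, Sh]. The measure $\nu_p$ is ergodic and invariant under flips, and its local probabilities are continuous in $p$. It is the only translation invariant measure with mean slope $p$ and entropy per site at least $-\sigma(p)$. The matrix $D^2\sigma=\pi\sum_i\cot(\pi\rho_i)\,e_i\otimes e_i$ is positive definite, and
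$$k_i\cdot D^2\sigma\,k_i=\frac1{V_i},\qquad V_i=\frac{\sin\pi\rho_j\,\sin\pi\rho_k}{\pi\sin\pi\rho_i},\qquad\{i,j,k\}=\{1,2,3\}.\tag{2.1}$$

The dynamics is monotone. If two height functions are ordered at $x$ and its neighbors, they remain ordered after a common attempt at $x$. The same holds after an upward attempt in the larger one only, or a downward attempt in the smaller one only. Heights are therefore increasing in the upward clocks and decreasing in the downward clocks. By the Harris inequality, increasing events are positively correlated when the initial state is deterministic.

Call a function on $\overline D$ *admissible* if it is continuous, equals $h_0$ on $\partial D$, and is locally Lipschitz in $D$ with gradient in $\mathcal T$.

**Definition 2.1.** An upper semicontinuous $u$ on $\overline D\times[0,\infty)$ is a *subsolution* if each $u(\cdot,t)$ is admissible and the following holds for smooth $\psi$: at every local maximum of $u-\psi$ in $D\times(0,\infty)$ where $\nabla\psi\in\mathcal T^\circ$, we have $\partial_t\psi\le\mathcal F(\nabla\psi,D^2\psi)$. *Supersolutions* are defined symmetrically, and a *solution* is both.

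No condition is imposed at frozen slopes. The next lemma shows that none is needed. It uses the continuity and positivity of $\mu$, which are proved independently in Section 4.

**Lemma 2.2.** *Let $u$ be a subsolution and $w$ a supersolution. Then $u\le w$ if either (i) $u(\cdot,0)\le h_0\le w(\cdot,0)$, or (ii) $u$ and $w$ do not depend on time.*

*Proof.* Let $\Psi_0(z)=\max_{p\in\mathcal T}p\cdot z$ and $\Psi(z)=\varepsilon\log\sum_ve^{v\cdot z/\varepsilon}$, where the sum is over the vertices of $\mathcal T$. Then $\nabla\Psi\in\mathcal T^\circ$ and $\Psi_0\le\Psi\le\Psi_0+2\varepsilon$.

Let $\mathcal S$ be the closure of the set of pairs $(x,y)$ joined by a segment in $D$. If $(x,y)\in\mathcal S$ and the segment meets $\partial D$ at $z$, then admissible functions $f,f'$ satisfy
$$f(x)-f'(y)\le\Psi_0(x-z)+\Psi_0(z-y)=\Psi_0(x-y).\tag{2.2}$$
So a positive maximum of $f(x)-f'(y)-\Psi(x-y)$ over $\mathcal S$ is an unconstrained local maximum. The points $x$ and $y$ need not be close.

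(i) Suppose $u>w$ somewhere. For small $\varepsilon$ and $\delta$, the function
$$u(x,t)-w(y,s)-\Psi(x-y)-\delta t-(t-s)^2/\gamma$$
has a positive maximum, bounded below uniformly in $\gamma$. For small $\gamma$ it is attained with $s,t>0$, because $h_0(x)-h_0(y)\le\Psi(x-y)$. The theorem of sums [CIL, Theorem 3.2] gives $p\in\mathcal T^\circ$, matrices $X\le Y$ and a number $a$ with $a+\delta\le\mathcal F(p,X)\le\mathcal F(p,Y)\le a$. This is a contradiction.

(ii) Suppose $u>w$ somewhere, and maximize $u(x)+\delta e^{\kappa x_1}-w(y)-\Psi(x-y)$. For small $\varepsilon,\delta$ the maximum is unconstrained. The theorem of sums gives jets $(p',X)$ for $u$ and $(p,Y)$ for $w$ with
$$|p-p'|=\delta\kappa e^{\kappa x_1},\qquad X+\delta\kappa^2e^{\kappa x_1}e_1\otimes e_1\le Y,\qquad\|Y\|\le C.$$
Divide the two viscosity inequalities by $\mu$ and subtract. Since $D^2\sigma$ is smooth in $\mathcal T^\circ$, we get $0\le C\kappa-c\kappa^2$, with constants depending only on $\Psi$ and $D$. This fails if we take $\kappa$ large and then $\delta$ small. ∎

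## 3. Random Walk Representation

Consider tilings of the torus $\mathbb Z^2/\ell\mathbb Z^2$. Such a tiling has slope $p$ if $\widetilde H(x)=H(x)-p\cdot x$ is periodic. Let $\mathbb P_\ell$ be the uniform measure on tilings of slope $p$. For a fixed direction $e_i$, let $S_j$ be the sum of $\widetilde H$ over the line $k_i\cdot x=j$.

**Proposition 3.1.** *Let $q$ lie in a compact subset of $\mathcal T^\circ$. For large $\ell$ there is a slope $p$ with $|p-q|\le C\ell^{-1}\log\ell$ that has at least $e^{-\ell^2\sigma(p)-o(\ell^2)}$ tilings and has the following properties. For each $i$ and each subset $A$ of a line of direction $e_i$:*

*(a) $\mathbb P_\ell(\eta_i=0\text{ on }A)\le C\ell^2e^{-c|A|}$.*

*(b) If $A$ is a union of $J$ intervals and $s\ge J\log^2\ell$, then $\mathbb P_\ell\big(|\sum_{x\in A}(\eta_i(x)-\rho_i)|\ge s\big)\le C\ell^2e^{-cs}$.*

*(c) If $1\le r\le\ell$ and $s\ge\log^2\ell$, then $\mathbb P_\ell(|S_{j+r}-S_j|\ge s\ell)\le C\ell^2e^{-cs^2\ell/r}$.*

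We call these slopes *regular*.

*Proof.* Give weight $w_i=\sin\pi\rho_i(q)$ to lozenges of type $i$. Let $F(w)$ be the average of $\log|w_1z+w_2z'+w_3|$ over $|z|=|z'|=1$. By [CKP, KOS], $F$ is smooth near $w$, with $\partial F/\partial\log w_i=\rho_i(q)$ and $F(w)=\sum_i\rho_i(q)\log w_i-\sigma(q)$.

For $|\alpha|=|\beta|=1$, the Kasteleyn determinant $\prod_{z^\ell=\alpha,\,z'^\ell=\beta}(w_1z+w_2z'+w_3)$ is a sum of the weights of all tilings with unimodular coefficients. Averaging the logarithm of its modulus over $\alpha,\beta$ shows that the total weight is at least $e^{\ell^2F(w)}$. Let $p$ be the slope with the largest total weight. This weight is at least $c\ell^{-2}e^{\ell^2F(w)}$.

Take $i=3$. The edges with $\eta_3=0$ on consecutive lines form $k=\ell(1-\rho_3)$ nonintersecting Bernoulli walks on a cycle. Their transfer matrix is the $k$-th exterior power of $w_1+w_2\mathsf S$, where $\mathsf S$ is the shift with $\mathsf S^\ell=(-1)^{k-1}$. Its eigenvectors are Slater determinants of Fourier modes.

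Take absolute values in the spectral expansion. The weight of the tilings of slope $p$ in which the walks occupy a given set $\mathsf X$ on a given line is then at most $\Xi(w)\mathbb Q(\mathsf X)$. Here
$$\Xi(w)=\prod_{z^\ell=(-1)^{k-1}}\big(|w_1+w_2z|^\ell+w_3^\ell\big),$$
and $\mathbb Q$ is the determinantal process with Hermitian kernel
$$K(x,y)=\frac1\ell\sum_z\frac{|w_1+w_2z|^\ell}{|w_1+w_2z|^\ell+w_3^\ell}\,z^{x-y}.$$
The function $\log|w_1+w_2z|$ crosses the level $\log w_3$ transversally. So Jensen's formula and the trapezoid rule give $\log\Xi(w)=\ell^2F(w)+O(1)$, locally uniformly in $w$. Hence the law of $\mathsf X$ under $\mathbb P_\ell$ is at most $C\ell^2\mathbb Q$.

The same upper bound holds with $w_i$ replaced by $w_ie^{\pm1/\ell}$. Comparing with the lower bound gives $e^{\pm\ell(\rho_i(p)-\rho_i(q))}\le C\ell^2$. This proves the bound on $|p-q|$, and the count of tilings follows.

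The Fourier multiplier of $K$ differs from the indicator of an arc by $O(1)$ in $\ell^1$ norm. Thus $K(x,x)=1-\rho_3(q)+O(1/\ell)$, $\operatorname{Tr}(K-K^2)=O(1)$, and $|K(x,y)|\le C/\operatorname{dist}(x,y)$. Under $\mathbb Q$, the number of points in $A$ is a sum of independent Bernoulli variables [HKPV]. This gives (a). For a union of $J$ intervals its variance is at most $CJ\log\ell$, so Bernstein's inequality gives (b).

For (c), note that $S_{j+1}-S_j=n_j-\ell\rho_1$, where $n_j$ counts the lozenges of type 1 between the two lines. Replace $w_1$ by $w_1e^\theta$ in $r$ consecutive strips, and call the new weights $w'$. The transfer matrices have common eigenvectors, so by Hölder's inequality the total weight is at most $\Xi(w')^{r/\ell}\Xi(w)^{1-r/\ell}$. For small $|\theta|$ this gives
$$\mathbb E_\ell\,e^{\theta(S_{j+r}-S_j)}\le C\ell^2\exp\big(C\ell r\theta^2+Cr|\theta|\log\ell\big).$$
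Take $\theta=\pm cs/r$. If $s>r$, the event in (c) is empty. ∎

A *gap* is a maximal interval on a line of direction $e_i$ on which $\eta_i=0$.

**Proposition 3.2.** *Let $\ell\to\infty$ along regular slopes $p\to p_0\in\mathcal T^\circ$. For each local $g$ and $\varepsilon>0$, and each sufficiently large fixed $K$, with $\mathbb P_\ell$-probability at least $1-e^{-c\ell^{1/5}}$ we have*
$$\frac1{\ell^2}\sum_x\Big|\frac1{K^2}\sum_{y\in[1,K]^2}\tau_{x+y}g-\mathbb E_{p_0}g\Big|\le\varepsilon,\qquad\sum_{\text{gaps longer than }K}(\text{length})^4\le\frac{C\ell^2}K.\tag{3.1}$$

*Proof.* Suppose that the first bound fails with probability $e^{-o(\ell^2)}$ along a subsequence, and condition on its failure. Any local limit of the conditioned measures is translation invariant, has mean slope $p_0$, and has entropy at least $-\sigma(p_0)$. It is therefore $\nu_{p_0}$. This contradicts the ergodic theorem when $K$ is large. So the failure probability is at most $e^{-c\ell^2}$.

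For the second bound let $k\ge K$ be dyadic and $m=\lceil\ell/k^5\rceil$. By Proposition 3.1(a), a given line has $m$ gaps of length at least $k$ with probability at most $C\ell^2(ek^5)^me^{-ckm}$. Since $km\ge\ell^{1/5}$, we may assume that no line has more than $\ell/k^5$ such gaps, for any $k$. Now sum over $k$ and over the lines. ∎

In particular $\mathbb P_\ell$ converges locally to $\nu_{p_0}$.

## 4. Closed Forms

Fix $p\in\mathcal T^\circ$. A *form* is a function $\omega$ on the tilings with $c_0=1$. We write $\omega_x=\tau_x\omega$ for its value on the flip $H\to H^x$. Let $\mathcal H$ be the Hilbert space of forms with inner product $\langle\omega,\omega'\rangle=\mathbb E_p[c_0\omega\omega']$.

The *exact* forms are $\mathsf Dg=D_0\sum_y\tau_yg$ with $g$ local. If $c_0c_y=1$ and $y\ne0$, the two flips commute and span a square, and we put $\operatorname{curl}_y\omega=D_0\omega_y-D_y\omega_0$. A *cycle* is a finite sum of forms $\kappa$ defined by
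$$\langle\kappa,\omega\rangle=\mathbb E_p[c_0c_y\,s\,\operatorname{curl}_y\omega]$$
for some $y$ and some local $s$. Cycles are local functions that do not depend on $p$.

Let $\xi$ be the projection of the constant form $1$ onto the orthogonal complement of the exact forms. Then $\mu=\|\xi\|^2=\langle\xi,1\rangle$. The form $1$ and all exact forms have zero curl, so $\xi$ is also orthogonal to cycles.

### 4.1. Towers

We describe direction $e_3$; the other two are symmetric. Call $x$ *free* if the heights at $x\pm e_1,x\pm e_2$ allow two values of $H(x)$. Call it *low* or *high* according to the value taken. In a maximal run of consecutive free sites on a line, the low sites come first, and every division into $u$ low and $d$ high sites is allowed. Only the last low site can be raised. At that site define $b_x=u(d+1)$.

**Lemma 4.1.** *Let $\psi$ be a function of the line label $j$, and let $\Delta\psi$ be its second difference. For every function $f$ of the tiling,*
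$$\mathbb E_\ell\sum_x\psi\,c_xb_xD_xf=-\mathbb E_\ell\Big[f\sum_x(\Delta\psi)\widetilde H(x)\Big].\tag{4.1}$$

*Proof.* On the left, a run contributes $\psi\cdot((u+1)d-u(d+1))=\psi\cdot(d-u)$ to the coefficient of $f(H)$. It therefore suffices to show that $\sum(u-d)=S_{j+1}+S_{j-1}-2S_j$, where the sum is over the runs on line $j$.

Let $m(x)$ be the mean of the values of $H(x)$ allowed by the four neighbors off the line. Then $\sum(u-d)=2\sum_x(m(x)-H(x))$. Each adjacent line allows one or two values, centered at the mean of its two neighbors of $x$. It allows just one exactly when $\eta_3=1$ on the edge facing $x$. With $\delta(x)=H(x+e_1)-H(x+e_2)$, it follows that
$$m(x)=\tfrac14\sum_{y=\pm e_1,\pm e_2}H(x+y)+\tfrac14\big(\delta(x+e_3)^2-\delta(x)^2\big).$$
The last term telescopes along the line. ∎

A run of length $r$ faces a gap of length at least $r$, and $b\le(r+1)^2$ on it. So (3.1) controls the contribution of long runs to $\sum_xb_x^2$. It follows that $b\in\mathcal H$, and that its truncations converge to it locally uniformly in $p$. Taking $\psi=1$ and $f=\sum_x\tau_xg$ in (4.1) and letting $\ell\to\infty$ shows that $b$ is orthogonal to exact forms.

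Given a run, $u$ is uniformly distributed, so $u(d+1)$ and $u(u+1)/2$ have the same mean. Hence $\langle b,1\rangle$ is the mean number of flips per site and unit time in the growth process of [BF, T1]. In that process each lozenge of type $i$ jumps at rate one to every position it can reach on one side along its line. Chhita and Ferrari [CF] proved that this number under $\nu_p$ equals $V_i$. Thus, in direction $e_i$,
$$\langle b,1\rangle=V_i.\tag{4.2}$$

### 4.2. Harmonic forms

**Proposition 4.2.** *Every form orthogonal to all exact forms and all cycles is a multiple of $\xi$. The mobility is positive and continuous. For each direction $e_i$, the form $(\mu/V_i)b-\xi$ lies in the closure of the cycles.*

*Proof.* Let $\alpha$ be a local form. On the torus, expand the expression
$$\sum_H(\text{divergence of }\alpha\text{ at }H)^2+\sum_{\text{squares}}(\operatorname{curl}\alpha)^2.$$
Any two upward flips from $H$ span a square, and so do any two downward flips. Their cross terms cancel between the two sums, as do the cross terms of consecutive flips that commute. The only consecutive upward flips that do not commute are a flip at $x$ followed by a flip at some $x-e_i$. Polarizing and passing to the local limit, we obtain for local $\omega$
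$$\langle\omega,\mathsf Dg_\alpha\rangle+\frac12\sum_y\mathbb E_p[c_0c_y\operatorname{curl}_y\omega\,\operatorname{curl}_y\alpha]=\langle\omega,\mathcal W\alpha\rangle,\qquad\mathcal W=-\mathcal A+2-B-B^*.\tag{4.3}$$
The terms have the following meaning.

- $g_\alpha$ is the flow of $\alpha$ into $H$ minus its flow out of $H$, through flips at $0$.
- $\mathcal A$ generates the flips that preserve $c_0=1$. Its Dirichlet form is $\sum_y\mathbb E_p[c_0c_y(D_y\alpha)^2]$.
- $B\alpha(H)=\sum_i(c_{-e_i}\alpha_{-e_i})(H^0)$. This operator is bounded and positivity preserving.

Since $\mathcal A$ generates a reversible particle system of finite range, it is essentially self-adjoint on local functions [Lg, Chapters I and IV]. Hence so is $\mathcal W$, and $\mathcal W\ge0$ by construction. The sum over $y$ in (4.3) is finite, so $\mathcal W\alpha$ is an exact form plus a cycle. A form orthogonal to both classes therefore lies in $\ker\mathcal W$.

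The semigroup $e^{-t\mathcal W}$ preserves positivity, and $\mathcal W\geq0$. So $\ker\mathcal W$ is closed under taking absolute values, and hence positive parts. Let $f\ge0$ lie in the kernel. By Duhamel's formula, the set $\{f>0\}$ is invariant under the moves of $\mathcal A$ and of $B$, in both directions. We show that it has null or full measure.

A tiling with a site that can be raised is a decreasing set $I\subset\mathbb Z^3$ with a cube $v$ that can be added. After translation we may ask whether $f>0$ at $(I,v)$. Fix a typical $I$ and consider the class of decreasing sets that differ from it in finitely many cubes. Two such sets to which $v$ can be added are connected, through their intersection, by flips that keep $v$ addable. So within the class the answer depends only on $v$.

Since $p\in\mathcal T^\circ$, the set $I$ contains only finitely many cubes above any given cube, and misses only finitely many below it. For $w=v+\hat e_i$, add to $I$ all cubes $\le w$ and then remove all cubes $\ge v$. The resulting set is in the class, and we can add first $v$ and then $w$ to it. By invariance under $B$, the answer is the same for $v$ and $w$, and hence for all cubes. It is thus a translation invariant function of $I$, which is constant by ergodicity.

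Every element of $\ker\mathcal W$ therefore has constant sign, so the kernel has dimension at most one.

Now write $b=\kappa+\beta$, where $\kappa$ lies in the closure of the cycles and $\beta$ is orthogonal to cycles and exact forms. By (4.2), $\langle\beta,\xi\rangle=\langle\beta,1\rangle=V_i>0$. Hence $\xi\ne0$, $\mu>0$, and $\beta=(V_i/\mu)\xi$. Finally, $\mu$ is an infimum of continuous functions of $p$ by definition. So is $1/\mu=V_i^{-2}\inf_\kappa\|b-\kappa\|^2$. Thus $\mu$ is continuous. ∎

## 5. Linear Response

A *wave of type $i$* is a smooth function of $y\in\mathbb R^2/\mathbb Z^2$, and possibly of time, that depends on $y$ only through $k_i\cdot y$. Fix $p_0\in\mathcal T^\circ$. In this section $\mu$, $V_i$, $D^2\sigma$ and $\mathcal H$ are taken at $p_0$.

Let $U(y,t)$, $0\le t\le2$, be a sum of three waves with $U(\cdot,0)=0$, and set
$$E=\mu^{-1}\partial_tU-\operatorname{tr}(D^2\sigma\,D^2U).$$
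This is again a sum of three waves. The *driven dynamics* on the torus attempts upward and downward flips at $x$, at time $\ell^2t$, with rates $e^{\pm\theta_x/2}$, where $\theta_x=M\ell^{-2}E(x/\ell,t)$.

**Proposition 5.1.** *For each $\varepsilon>0$ there is $\delta_0>0$ such that the following holds for large $\ell$, all $M\in[\ell^{1/30},\ell^{1/20}]$, and all regular $p$ with $|p-p_0|\le\delta_0$. Start the driven dynamics from the largest height function below $p\cdot x$. Then with probability at least $1-e^{-M^{1/4}}$,*
$$\sup_{x,\ t\le2}\big|H(x,\ell^2t)-p\cdot x-MU(x/\ell,t)\big|\le\varepsilon M.$$

*Proof.* It suffices to consider sequences $\ell\to\infty$ and $p\to p_0$. Extend $U$ to $[0,3]$ so that it vanishes near $t=3$.

We first start the dynamics from $\mathbb P_\ell$, with $H(0)=0$. By Proposition 3.1(b), the *flat event* that $|\widetilde H|\le\log^3\ell$ at time zero has probability at least $1/2$. On this event the process stays within $\log^3\ell+1$ of the process in the statement, when both use the same clocks. Estimates on heights with precision $\varepsilon M$ therefore transfer from one process to the other.

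Put $u_t(x)=\widetilde H(x,\ell^2t)/M$, and
$$(\varphi,u)=\ell^{-2}\sum_x\varphi(x/\ell)u(x),\qquad[\varphi]=\int_0^3(\varphi_t,du_t).$$
Call an event *negligible* if its intersection with the flat event has probability at most $e^{-cM^2}$. We write $\approx$ when a difference exceeding any fixed $\varepsilon>0$ is negligible.

The density of the driven law with respect to the stationary undriven law has second moment at most $e^{C_*M^2}$. Hence any event of undriven probability at most $e^{-2C_*M^2}$ is negligible. By stationarity, the undriven process visits a set of tilings before time $3\ell^2$ with probability at most $C\ell^4$ times its measure. So we may assume that (3.1) holds at all times, for any fixed finite family of local functions.

Let $\sum^*$ denote a sum over all flips available from $H$, where a downward flip is given the value of its reverse. By (3.1), for a local form $\omega$ and a piecewise continuous $\varphi$,
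$$\ell^{-2}\sum\nolimits^*\varphi(x/\ell)\,\omega_x\approx2\langle\omega,1\rangle\int\varphi.\tag{5.1}$$
The second bound in (3.1) extends this to the square of a local form plus a multiple of $b$.

For small $\gamma$, choose a local $g$ such that $\zeta=1+\mathsf Dg$ satisfies $\|\zeta-\xi\|\le\gamma$. For a test function $\varphi(y,t)$ put
$$F(H)=M\ell^{-2}\sum_x\varphi(x/\ell,t)\big(H(x)+\tau_xg\big).$$
If $\varphi$ is smooth in $y$, then $D_xF=M\ell^{-2}(\varphi\,\zeta_x+O(1/\ell))$. The jumps of $F$ along a trajectory add up to $M^2[\varphi]+O(M)$.

*Step 1: waves.* Let $\varphi$ be a wave of type $i$. Let $\mathcal L$ be the undriven generator, and define
$$R=\mathcal LF-(\mu/V_i)M\ell^{-2}\sum_x(\Delta\varphi)\widetilde H(x).$$
By Proposition 4.2 there is a cycle $\kappa$ with $\|\zeta-(\mu/V_i)b+\kappa\|\le2\gamma$. Weight the boundary of each square in the definition of $\kappa$ by the value of $\varphi$ at its base site. This gives a flow on the torus that is exactly divergence free and equals $\varphi\,\kappa_x+O(1/\ell)$. Together with (4.1), it yields for every $f$
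$$\mathbb E_\ell[Rf^2]=-M\ell^{-2}\,\mathbb E_\ell\sum_xc_x\varrho_xD_x(f^2),\qquad\varrho_x=\varphi\cdot\big(\zeta-(\mu/V_i)b+\kappa\big)_x+O(1/\ell).$$
By the Cauchy–Schwarz inequality, for every real $A$,
$$A\,\mathbb E_\ell[Rf^2]\le\mathbb E_\ell\sum_xc_x(D_xf)^2+\mathbb E_\ell[Wf^2],\qquad W=\tfrac12A^2M^2\ell^{-4}\sum\nolimits^*\varrho_x^2.$$
The Feynman–Kac formula then gives $\mathbb E\exp\int(AR-W)\le1$ for the stationary undriven process, where the integral is over microscopic time. When (3.1) holds at all times, $\int W\le CA^2\gamma^2M^2$. Take $|A|$ large and then $\gamma$ small. We conclude that $|\int R|>\varepsilon M^2$ is negligible.

Under the driven law, the drift of $F$ is $\mathcal LF+\frac12\sum^*\theta_xD_xF+O(M^3\ell^{-4})$. By (5.1), the time integral of the middle term is $M^2\langle\zeta,1\rangle\iint\varphi E$ up to an arbitrarily small multiple of $M^2$, and $\langle\zeta,1\rangle=\mu+O(\gamma)$. The martingale part has jumps $O(M\ell^{-2})$ and quadratic variation $O(M^2)$. By the exponential martingale inequality, it exceeds $\varepsilon M^2$ only on a negligible event. Therefore
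$$[\varphi]\approx\mu\iint\varphi E+\frac\mu{V_i}\int(\varphi_t'',u_t)\,dt,$$
where primes denote derivatives in the variable $k_i\cdot y$.

By (2.1), $U$ satisfies this identity exactly. Given a wave $\chi$ of type $i$ with $\chi_3=0$, solve the backward heat equation $-\partial_t\varphi-(\mu/V_i)\varphi''=\partial_t\chi$ with $\varphi_3=0$. Subtracting the two identities gives $\int(\partial_t\chi,u_t-U_t)\,dt\approx0$. That is,
$$[\chi]\approx\iint\chi\,\partial_tU.\tag{5.2}$$
This applies to $\chi=\partial_tU$ and to $\chi=E$. Since $U$ vanishes at both ends of the time interval,
$$[E]\approx\mu^{-1}\iint(\partial_tU)^2.\tag{5.3}$$

*Step 2: all other modes.* Let $\varphi$ now be arbitrary, and fix $s\in(0,1/2)$. For a flip $H\to H'$ with rate $r$ and reverse rate $r'$, put $\beta=F(H')-F(H)$. We claim that under the driven law
$$\mathbb E\exp\Big(\sum_{\text{jumps}}s\big(2\beta-\log(r/r')\big)-\int\mathcal V\Big)\le1,\qquad\mathcal V(H)=\frac s{2(1-s)}\sum_{H'}r\beta^2\cosh\beta.\tag{5.4}$$
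Let $f_t$ be the Feynman–Kac density of this exponential with respect to $\mathbb P_\ell$, so that $f_0=1$. Let $q=1/(1-s)$. For each pair $\{H,H'\}$ related by a flip, write
$$a=f_t(H)^qr,\qquad a'=f_t(H')^qr',\qquad y=\tfrac12\log(a/a').$$
The contribution of this pair to $q^{-1}\frac d{dt}\sum_Hf_t^q$ is
$$2\sqrt{aa'}\,\big[\cosh\big((1-2s)y+2s\beta\big)-\cosh y\big].$$
It can be positive only if $|y|\le|\beta|$. Moreover $((1-2s)y+2s\beta)^2-y^2\le s\beta^2/(1-s)$ for all $y$. So the contribution is at most $\frac{a+a'}2\cdot\frac s{1-s}\beta^2\cosh\beta$, which is cancelled by $\mathcal V$. Thus the $L^q$ norm of $f_t$ does not increase, and (5.4) follows.

The sum of $\log(r/r')$ over the jumps is $M^2[E]$. By (5.1), $M^{-2}\int\mathcal V\approx\frac s{1-s}\|\zeta\|^2\iint\varphi^2$. Taking $s$ and $\gamma$ small, we find that outside a negligible event
$$2[\varphi]-[E]\le\mu\iint\varphi^2+\varepsilon.\tag{5.5}$$
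Here $\varphi$ may jump in time or across finitely many segments, since only $O(\ell)$ sites are affected by a spatial jump.

Apply (5.5) to $\varphi=\mu^{-1}\partial_tU+\delta\,\psi(y)\mathbf 1_{t\le t_0}$, where $\psi$ is the indicator of a parallelogram. By (5.2) and (5.3), the terms of order zero in $\delta$ cancel. What remains is
$$2\delta\,(\psi,u_{t_0}-U_{t_0})\le C\delta^2+C\varepsilon.$$
Using both signs of $\delta$, we obtain, uniformly in $t_0$ and in the position of the parallelogram,
$$(\psi,u_{t_0}-U_{t_0})\approx0.\tag{5.6}$$

*Step 3: uniform convergence.* We now use the deterministic initial state. Fix $t\le2$ and a site, which we take to be $0$. Let $P$ be the probability that $u_t(0)>U(0,t)+\varepsilon$.

For small $\delta$, let $U'=U+C\delta t$, with $C$ so large that its field $E'$ dominates $E(\cdot+z)$ for all $|z|\le4\delta$. Let $v=u'_t-U'_t$ be the error of the process driven by $E'$. By monotonicity and translation invariance, if $\delta$ is small compared with $\varepsilon$, then
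$$\mathbb P(v(x)>\varepsilon/2)\ge P\qquad\text{for all }|x|\le4\delta\ell.$$

Use the coordinates $x=je_1+me_3$, and consider the strip $0\le j<\delta'\ell$, where $\delta'\ll\delta$. Let $J=\lfloor M^{3/2}\rfloor$, $d=\lfloor\delta\ell/J\rfloor$ and $I=[0,Jd)$. By (5.6), with probability at least $1/2$ the average of $v$ over the part of the strip with $m\notin I$ is at least $-\varepsilon\delta/100$. So for some deterministic $j$, the event
$$\ell^{-1}\sum_{m\notin I}v(j,m)\ge-\varepsilon\delta/100$$
has probability at least $1/(2\ell)$. Intersect it with the $J$ events $v(j,kd)>\varepsilon/2$, $0\le k<J$. All these events are increasing, so the intersection has probability at least $P^J/(2\ell)$.

We show that the intersection is negligible. For $0\le a<d$, the sum $\sum_k(\widetilde H(j,kd+a)-\widetilde H(j,kd))$ is a count of the kind in Proposition 3.1(b). It exceeds $\varepsilon JM/8$ in absolute value with equilibrium probability at most $e^{-cM^{5/2}}$, so this event is negligible. Outside it, the average of $v$ over the whole line $j$ is at least $\varepsilon\delta/8$.

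By Proposition 3.1(c), the averages of $v$ over two lines of the strip differ by more than $\varepsilon\delta/16$ with equilibrium probability at most $e^{-cM^2/\delta'}$. This is negligible when $\delta'$ is small. The average of $v$ over the strip is then at least $\varepsilon\delta/16$, which is negligible by (5.6).

Hence $P^J\le C\ell e^{-cM^2}$, and so $P\le e^{-c\sqrt M}$. Deviations below $U$ are treated in the same way. Finally, take a union bound over sites and integer microscopic times. Outside an event of probability $e^{-c\sqrt M}$, no site makes more than $\sqrt M$ attempts in a unit of time. ∎

## 6. Identification of the Limit

Let $\mathcal C=\overline B\times[t_1,t_2]$, where $B$ is a disc with closure in $D$. Let $\Gamma_\varepsilon$ be the set of points of $\mathcal C$ with $t=t_1$ or $\operatorname{dist}(x,\partial B)\le\varepsilon$.

**Proposition 6.1.** *Let $\psi$ be smooth, with $\nabla\psi\in\mathcal T^\circ$ and $\partial_t\psi>\mathcal F(\nabla\psi,D^2\psi)$ on $\mathcal C$. For each $\varepsilon>0$ and large $n$, with probability at least $1-e^{-n^c}$,*
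$$\sup_{\mathcal C}(h_n-\psi)\le\sup_{\Gamma_\varepsilon}(h_n-\psi)+\varepsilon.$$
*The symmetric statement holds for strict subsolutions.*

*Proof.* Let $\ell=\lfloor n^{0.51}\rfloor$ and $M=\ell^2/n$. Choose $\delta<2^{-10}$ such that at every $z_0\in\mathcal C$ the quantities
$$p_0=\nabla\psi(z_0),\qquad X=D^2\psi(z_0)+\delta\,\mathrm{Id},\qquad a=\partial_t\psi(z_0)-2\delta^2$$
satisfy $a>\mathcal F(p_0,X)$.

The matrices $k_i\otimes k_i$ span the symmetric matrices. So there is a sum of three waves $U$, vanishing at $t=0$, that equals $\frac12y\cdot Xy+at$ for $|y|_\infty\le1/8$ and $1\le t\le2$. On this set its field $E$ exceeds $\lambda$. Let $\varepsilon'=\delta^2/10$. Cover $\mathcal C$ by finitely many small neighborhoods of such points $z_0$, in each of which Proposition 5.1 applies with precision $\varepsilon'/2$.

Cut microscopic time into slabs of length $\ell^2$. A *cell* is the product of a slab with a square of radius $\ell/8$ around a site $x\in nB$. We use only sites at distance more than $\varepsilon n$ from the boundary of $nB$.

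For each cell, choose a regular slope within $C\ell^{-1}\log\ell$ of the value of $\nabla\psi$ at the center of its base. Place on the cell the part $1\le t\le2$ of a driven process $H^*$ with this slope. Since $E>\lambda$ in the cell, we can couple $H^*$ to $H_n$ so that the inequality $H_n\le H^*$ propagates inward from the bottom and sides of the cell. Do this for each cell and each of the $O(n)$ relevant vertical translations. By a union bound, all these processes satisfy Proposition 5.1.

Write $\psi_n(x,t)=n\psi(x/n,t/n^2)$, and use coordinates $|y|_\infty\le1/8$, $0\le s\le1$ in a cell. Taylor expansion gives
$$|H^*-\psi_n-\gamma-MQ(y,s)|\le\varepsilon'M,\qquad\tfrac\delta4|y|^2-3\delta^2s\le Q(y,s)\le\delta|y|^2-\delta^2s.$$
The constant $\gamma$ can be changed by any integer through the vertical translation. Note that $Q\ge0$ on the bottom of the cell, $Q\ge10\varepsilon'$ on its sides, and $Q(0,s)\le-10\varepsilon's$.

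Let $m=n\sup_{\Gamma_\varepsilon}(h_n-\psi)$. Suppose that $H_n-\psi_n\le m$ at the beginning of a slab, and let $m^*$ be the larger of $m$ and the supremum of $H_n-\psi_n$ over the slab. In each cell choose $\gamma$ within distance one above $\max(m+\varepsilon'M,\ m^*-9\varepsilon'M)$. Then $H_n\le H^*$ on the bottom and sides, and hence at the center. So at the center
$$H_n-\psi_n\le\max\big(m+2\varepsilon'M,\ m^*-8\varepsilon'M\big)+1-10\varepsilon'Ms.$$
Taking the supremum gives $m^*\le m+2\varepsilon'M+1$. The same inequality at $s=1$ then gives $H_n-\psi_n\le m$ at the end of the slab. The proposition follows by induction, since $M=o(n)$. ∎

*Proof of Theorem 1.1.* The claims about $\mu$ are in Proposition 4.2. Put all the processes on one probability space. By the Borel–Cantelli lemma, almost surely Proposition 6.1 holds for large $n$, for all rational cylinders, rational $\varepsilon$, and polynomials $\psi$ with rational coefficients.

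Let $\overline h(z)=\limsup_{n\to\infty,\,z'\to z}h_n(z')$, and define $\underline h$ with $\liminf$. Heights are Lipschitz and the boundary heights are fixed, so $\overline h(\cdot,t)$ is admissible. Suppose that the subsolution inequality fails at a local maximum of $\overline h-\psi$. We may assume that the maximum is strict. Approximating $\psi$ by a polynomial on a small cylinder then contradicts Proposition 6.1. So $\overline h$ is a subsolution.

We check the initial condition. Suppose that $\overline h(\cdot,0)-\varphi$ has a strict local maximum at $x_0$, with $\nabla\varphi(x_0)\in\mathcal T^\circ$. Apply Proposition 6.1 to $\varphi+Ct$ on $\overline B\times[0,t_2]$, with $B\ni x_0$ small and then $t_2$ small. This gives $\overline h(x_0,0)-\varphi(x_0)\le\max_{\overline B}(h_0-\varphi)$. Shrinking $B$ gives $\overline h(x_0,0)\le h_0(x_0)$.

If $\overline h(\cdot,0)>h_0$ somewhere, then $\overline h(x,0)-h_0(y)-\Psi(x-y)$ has a positive maximum over $\mathcal S$, for $\Psi$ close to $\Psi_0$. By (2.2) it is unconstrained. The previous paragraph then gives $\overline h(x,0)\le h_0(x)\le h_0(y)+\Psi(x-y)$, a contradiction.

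Symmetrically, $\underline h$ is a supersolution with $\underline h(\cdot,0)\ge h_0$. Lemma 2.2(i) gives $\overline h\le\underline h$. So both equal the unique solution, and the convergence is locally uniform. ∎

*Proof of Corollary 1.2.* Take the upper and lower limits, as $t\to\infty$, over all solutions with the given boundary values. By stability of viscosity solutions, they are a stationary subsolution and a stationary supersolution. By Lemma 2.2(ii) they coincide. Hence all solutions converge to one function $h^*$, uniformly in the initial data.

Every sequence of initial tilings has a uniformly convergent subsequence. So Theorem 1.1 gives the claim at time $T$, and the Markov property gives it at later times. For $\lambda=0$ we may start from the uniform measure, which identifies $h^*$ as the limit shape. ∎

## 7. Ising Droplets

The matrix $\mathbf A(q)$ is undefined on the coordinate planes, so we must prescribe what happens there.

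**Definition 7.1.** Let $u$ be bounded and upper semicontinuous on $\mathbb R^3\times[0,\infty)$, and constant for $X$ outside a fixed compact set. It is a *subsolution* of (1.3) if the following hold at each local maximum $(X,t)$ of $u-\psi$ with $t>0$.

(a) If $\psi$ is smooth and all $\partial_i\psi\ne0$, then $\partial_t\psi\le\operatorname{tr}(\mathbf A(\nabla\psi)D^2\psi)$.

(b) If $\psi=a(t)+C\sum_j(X_j-Y_j)^4$ with $C>0$, and $X_i=Y_i$ for some $i$, then $a'(t)\le0$.

We call $u$ a *supersolution* if $-u$ is a subsolution, and a *solution* if it is both.

Condition (b) is what the usual semicontinuous envelopes [CIL] require of these test functions. Indeed, $\mu\le\min_i\rho_i$ implies that $\mathbf A$ is bounded, and that $\mathbf A_{jj}(q)\to0$ when $q$ approaches a coordinate plane with $q_j$ bounded away from zero.

**Lemma 7.2.** *If $u$ is a subsolution, $w$ is a supersolution with the same value at infinity, and $u\le w$ at time zero, then $u\le w$.*

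*Proof.* Otherwise, for small $\delta$ and $\gamma$, the function
$$u(X,t)-w(Y,s)-\gamma^{-1}\Big(\sum_j(X_j-Y_j)^4+(t-s)^2\Big)-\delta t$$
has a positive maximum with $s,t>0$. Put $a=2(t-s)/\gamma$. If $X_i=Y_i$ for some $i$, then (b) gives $a+\delta\le0\le a$. Otherwise the common gradient has nonzero coordinates. Then (a) and the theorem of sums give a contradiction, as in Lemma 2.2. ∎

### 7.1. Erosion of a cube

To verify (b) we show that the middle of an edge of a cube erodes very slowly.

**Lemma 7.3.** *Run the flip dynamics on plane partitions with base $[1,L]^2$, starting from the empty one. Let $1\le d\le L$, $\Lambda=\log(2L/d)$ and $\Lambda^2\le t\le L^2$. For large $L$, with probability at least $1-e^{-c\log^2L}$, the column $(d,d)$ has height at most $C\sqrt t\,\Lambda^3$ up to time $t$.*

*Proof.* First restrict the base to a Young diagram $Y\subset[1,L]^2$ of area $A\ge d^2$. Let $w=C_1\sqrt t\,\Lambda$. The chain is symmetric and has at most $2A$ moves from each state. By Davies' bound [D], for $s\le t$ and $\theta>0$, a given state of volume $v$ has probability at most
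$$\exp\big(-\theta v+2At(\cosh\theta-1)\big)$$
at time $s$. We take $\theta=\Lambda/\sqrt t$.

To count states, cut $Y$ along the diagonal into at most $2\sqrt A$ rows and columns. A piece of length $a$ carries a partition with at most $a$ parts. Evaluate the generating functions at $e^{-1/w}$. The number of states of volume at most $Aw$ is then at most
$$e^A\prod_{\text{pieces}}\ \prod_{m\le a}(1+w/m)\le\exp\big(3A+A\log(1+w/\sqrt A)\big)\le e^{CA(\Lambda+\log C_1)}.$$
For large $C_1$, the volume therefore exceeds $Aw$ before time $t$ with probability at most $L^Ce^{-A\Lambda^2}$. Note that $A\Lambda^2\ge c\log^2L$.

Now let $a_k=2^{-k}L^2$ and $Y_k=\{(i,j)\in[1,L]^2:ij\le a_k\}$. As long as $a_k\ge d^2$, we have $d^2\le|Y_k|\le Ca_k\Lambda$. Suppose that the columns outside $Y_k$ stay below height $z_k$. By monotonicity, the volume above $z_k$ is then at most $|Y_k|w$. So the columns outside $Y_{k+1}$ stay below $z_k+C\Lambda w$. Starting from $z_0=0$, after $C\Lambda$ steps the column $(d,d)$ lies outside $Y_k$. ∎

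**Proposition 7.4.** *There is $c_0>0$ such that the following holds for fixed $\varepsilon\le1/10$ and $\delta$ with $\sqrt\delta\log^3(2/\varepsilon)\le c_0$. Suppose that all spins in a cube of large side $L$ are initially minus. With probability at least $1-e^{-c\log^2L}$, every site of the cube farther than $\varepsilon L+1$ from the faces and farther than $L/4$ from the corners, in the sup norm, stays minus until time $\delta L^2$.*

*Proof.* Let $v=\varepsilon/(\delta L)$ and $m(t)=\lceil vt\rceil$. We force the outer $m(t)$ layers of the cube, and its exterior, to be plus. This only decreases the minus set.

First consider a single corner, at the origin. The plus set in $[1,L]^3$ is a plane partition that evolves by flips and is forced to contain $\{\min_iX_i\le m(t)\}$. Call $\min_iX_i-m(t)$ the *depth* of $X$. We construct numbers $z(d)$ such that, until time $\delta L^2$, every plus site of depth greater than $d$ has all coordinates at most $z(d)$.

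Let $d_0$ be a power of two in $[2\varepsilon L+2,\,4\varepsilon L+4]$. Remove all the forced layers at time zero and apply Lemma 7.3. This shows that we may take
$$z(d_0)=\varepsilon L+1+C\sqrt\delta\,L\log^3(2/\varepsilon).$$

Given $z(d)$ and a time $s$, let $s_0=\max(0,s-2d/v)$. At time $s_0$, every plus site with $\min_iX_i>m(s)$ has depth greater than $d$. So the plus set at time $s_0$ lies in
$$\{X_1\le m(s)\}\cup\{X_2\le m(s)\}\cup\{X_3\le z(d)\}.$$
Force this whole set to be plus during $[s_0,s]$. Its complement is a fresh corner, to which Lemma 7.3 applies. The other two coordinates are treated in the same way. After a union bound over time, we may take
$$z(d/2)=z(d)+C\sqrt{d/v}\,\log^3(2L/d).$$
Summing over dyadic $d\le d_0$ gives $z(1/2)\le\varepsilon L+1+C\sqrt\delta\,L\log^3(2/\varepsilon)\le L/4$.

Run the eight corner processes with the Ising clocks. On the event just described, their unforced parts stay within $L/4$ of their corners. Every other site of the shrinking cube has at least four minus neighbors. So together the eight processes form the forced Ising dynamics. ∎

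### 7.2. Proof of Theorem 1.3

Couple the dynamics started from all the sets $\{u_0(\cdot/n)>s\}$, $s\in\mathbb R$, by using the same clocks. The minus sets remain nested, so after rescaling they are the superlevel sets of a function $u_n(X,t)$. This function stays constant outside a fixed cube, because a site outside a cube has at most one neighbor in it.

Let $\overline u$ and $\underline u$ be the upper and lower limits of $u_n$, as in Section 6. As there, we work on the almost sure event that our estimates hold for large $n$ and all rational parameters. Proposition 7.4, applied to small cubes of either sign, gives $\overline u=\underline u=u_0$ at time zero. We show that $\overline u$ is a subsolution. By spin symmetry $\underline u$ is then a supersolution, and Lemma 7.2 proves part (i).

*Condition (b).* Suppose that $\overline u=\psi=0$ at the maximum $(X,t)$, that $X_3=Y_3$, and that $a'(t)=\alpha>0$. After reflections, $X_1\ge Y_1$ and $X_2\ge Y_2$. For small $r$ consider the cube
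$$X+[-r+r^4,\,r^4]^2\times[-r/2,\,r/2].$$
On this cube, at time $t-r^3$, we have $\overline u\le\psi\le-\alpha r^3/2+Cr^4$. So $u_n<-\alpha r^3/4$ there for large $n$. Apply Proposition 7.4 to the plus phase, with $L=rn$, $\delta=2r$ and $\varepsilon=r^3/2$. It shows that $u_n\le-\alpha r^3/4$ in a neighborhood of $(X,t)$, contradicting $\overline u(X,t)=0$.

*Condition (a).* Suppose that (a) fails at a strict local maximum $z_0$, where $\overline u=\psi=0$. After reflections, all $\partial_i\psi<0$. In the coordinates (1.1), for small $s$ the set $\{\psi>s\}$ is locally the region below a graph $\psi^s(x,t)$ with gradient in $\mathcal T^\circ$. The direction $e_i$ lifts to the tangent vector $-T_i$ of this graph. Differentiating the equation $\psi=s$ once in time and twice along $e_i$ shows that $\psi^s$ is a strict supersolution of (1.2) with $\lambda=0$.

Choose a small region $\overline B\times[h_1,h_2]\times[t_1,t_2]$ around $z_0$ in which these graphs stay away from the heights $h_1$ and $h_2$. Near its parabolic boundary, $u_n\le\psi-\kappa$ for some small $\kappa>0$ and all large $n$. Let $S=\{u_n>-\kappa/2\}$. Then $S$ avoids a neighborhood of the height $h_2$.

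Let $H(x,t)$ be the height of the highest cube of $S$ above $x$ in this region, or $nh_1$ if there is none. On $\Gamma_\varepsilon$ we have $H/n\le\psi^{\kappa/2}+o(1)$.

The proof of Proposition 6.1 uses only that heights are $O(n)$ and that the inequality $H\le H^*$ can be propagated into a cell. The latter holds here if $H^*$ is driven by the Ising clocks of the cubes adjacent to its surface, with extra upward attempts and fewer downward ones. Indeed, the Ising rule is monotone, and on decreasing sets it is the flip rule. Hence $H/n\le\psi^{\kappa/2}+o(1)$ on the whole cylinder. So $S$ avoids a neighborhood of $z_0$, and $\overline u(z_0)\le-\kappa/2$. This is a contradiction.

*Part (ii).* We first show that the droplet $[1,L]^3$ disappears by time $TL^2$, for a constant $T$. It never leaves $[1,L]^3$. It is also dominated by the flip dynamics of decreasing subsets of the box $[-2L+1,L]^3$, started from the full box. This is the Glauber dynamics on a hexagon, whose limit shape passes through the center of the box by symmetry. By Corollary 1.2, with high probability the cube $(1,1,1)$ is absent at time $TL^2$. Then so is all of $[1,L]^3$.

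Now let $u_0=(2-\|X\|_K)_+$, where $\|\cdot\|_K$ is the gauge of $K$. Put $m(t)=\max_Xu(X,t)$. This function is continuous, with $m(0)=2$, and it vanishes for large $t$ by the previous paragraph. Choose $t_K\in(0,\infty)$ with $m(t_K)=1$.

The set $\{u_0>s\}$ is the interior of $(2-s)K$. By the uniform convergence of $u_n$, with probability tending to one, the droplet started from $n\{u_0>s\}$ is alive at time $t_Kn^2$ if $s<1$. It has disappeared by then if $s>1$. Take $n$ to be $L/(2-s)$, rounded in the appropriate direction, and let $s\to1$ from each side. By monotonicity, $\tau_L/L^2\to t_K$ in probability. ∎
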